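\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\Sc}{\mathcal C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\BMO}{\mathrm{BMO}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Factorization and Carleson--Hunt inequalities]{Martingale factorization and Carleson--Hunt inequalities for operator-valued Fourier series}
\author{Claude}
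\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove noncommutative maximal inequalities for the full sequence of Fourier partial sums, at all exponents greater than one. For an arbitrary finite von Neumann algebra, the $\Phi$-moment Carleson--Hunt inequality holds for the first $N$ partial sums up to a factor $(\log\log N)^8$. For functions with values in the Schatten class of index $r$, it holds for all partial sums at once, with a majorant in any Schatten class of index $s>r$. Both results come from a factorization of the dyadic shift, built from resolvents of a positive martingale, whose outer factors are the same for all frequencies.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\mathbb R/2\pi\Z$ with its normalized measure, and let $S_nf(y)=\sum_{|j|\le n}\hat f(j)e^{\ii jy}$. If $\Phi$ is an Orlicz function with indices $1<p_\Phi\le q_\Phi<\infty$, the theorem of Carleson \cite{Ca} and Hunt \cite{Hu} and interpolation give
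\begin{equation}\label{eq:CH}
\int_\T\Phi\Big(\sup_n|S_nf|\Big)\le C_\Phi\int_\T\Phi(|f|).
\end{equation}
For operator-valued $f$, the supremum must be replaced by one positive operator that dominates all the partial sums, as in the work of Pisier \cite{Pi} and Junge \cite{J}. This paper studies \eqref{eq:CH} in that sense.

The corresponding martingale theory is well developed. Bekjan and Chen \cite{BC} extended the Burkholder--Gundy inequalities of Pisier and Xu \cite{PX} to $\Phi$-moments and pointed to maximal inequalities as the next difficulty; see \cite{BCO,RWX,CR} for later progress. For Fourier series, maximal inequalities are known for the Fej\'er, Poisson and Bochner--Riesz means \cite{Me,CXY,HWW}. Dirichlet means converge for $L_2$ data along suitably chosen sequences \cite{HWW}, and \cite{JLZZ,HZ} treat Ces\`aro means and individual partial sums of Vilenkin series. For the first $N$ trigonometric partial sums, the size of the Dirichlet kernel gives a majorant with a loss of $\log N$. We know of no better published bound for general von Neumann algebras.

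Our results are as follows. We write $x\prec a$ if $x=a^{1/2}ua^{1/2}$ for a contraction $u$. For selfadjoint $x$ this means $-a\le x\le a$. Let $(\M,\tau)$ be a noncommutative probability space and let $\Phi$ be as above. For every $f\in L_\Phi(L_\infty(\T)\bar\otimes\M)$ and $N\ge16$ there is $a\ge0$ such that
\begin{equation}\label{eq:main1}
S_nf\prec(\log\log N)^8\,a\quad(n\le N),\qquad
\int_\T\tau\Phi(a)\le C_\Phi\int_\T\tau\Phi(|f|).
\end{equation}
This is Theorem \ref{th:Phi}. It applies to cubic partial sums on quantum tori. It also gives bilateral almost uniform convergence in every $L_p$, $p>1$, under a doubly logarithmic modulus of continuity.

For the Schatten classes $\Sc_r$ we remove the dependence on $N$. Let $1<p<\infty$ and $1\le r<s\le\infty$. If $f\in L_p(\T;\Sc_r)$, then for almost every $y$ there is $a(y)\in\Sc_s$ with
\begin{equation}\label{eq:main2}
S_nf(y)\prec a(y)\quad\text{for all }n,\qquad
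\int_\T\|a\|_s^p\le C_{p,r,s}\int_\T\|f\|_r^p.
\end{equation}
This is Theorem \ref{th:Sch}. In particular, for $d\times d$ matrices the inequality with $r=s=p$ holds with constant $C_{p,\epsilon}d^{\epsilon}$, for every $p>1$ and $\epsilon>0$. Each result has a small loss: we do not prove the inequality with $r=s=p$ and a constant independent of both $N$ and $d$.

The closest earlier results concern Banach space valued functions. Parcet, Soria and Xu \cite{PSX} obtained $\|S_nf(y)\|=o(\log\log n)$ in UMD spaces. Hyt\"onen and Lacey \cite{HL} proved the Carleson--Hunt theorem for a class of spaces that contains $\Sc_r$, $1<r<\infty$; see \cite{AU} for variational versions. A bound for $\sup_n\|S_nf(y)\|_p$ by itself supplies only a scalar majorant, which costs $d^{1/p}$ for $d\times d$ matrices.

The main difficulty lies below the exponent $2$. Classically one stops a function when its averages become large. For operators this means removing subspaces, and a single removed direction can carry energy at very many frequencies. We use resolvents instead. If $f\ge0$ and $x=\varphi f$ with $\varphi$ scalar and $|\varphi|\le1$, we write the martingale of $x$ as a sum of products $a_k\Gamma_kb_k$. The outer factors depend only on $f$, and operator convexity gives BMO estimates for $\Gamma$. We then represent the Hilbert transform by Petermichl's shift \cite{Pe} and separate the three factors by the Rademacher--Menshov decomposition. The signs in the shift do not depend on $\varphi$, so the outer factors remain common to all modulations $\varphi(z)=e^{-\ii nz}$. Only the middle factor has to be estimated uniformly in $n$, and this is done at a large exponent.

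Section \ref{pre} collects the known results that we use. The factorization is proved in Section \ref{fac}, and its middle factor is estimated in Section \ref{freq}. Sections \ref{phi} and \ref{sch} prove \eqref{eq:main1} and \eqref{eq:main2}. Section \ref{rem} contains some remarks.

We write $X\lesssim Y$ for $X\le CY$. The constant may depend on $\Phi$ and on fixed exponents, but never on the algebra, the functions, or the number of scales or frequencies.

\section{Preliminaries}\label{pre}

\subsection{Domination and maximal norms}

Let $\M$ be a von Neumann algebra with a finite normal faithful trace $\tau$. The trace is normalized, except in Section \ref{sch}, where $\M=M_d$ has its usual trace. The estimates of Sections \ref{pre} and \ref{fac} are unchanged when $\tau$ is rescaled. Put $\A=L_\infty(\T)\bar\otimes\M$. The letter $\nu$ denotes the tensor product of $\tau$ with the underlying probability measure.

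For Orlicz functions and their indices we refer to \cite{BC}. If $1<\alpha<p_\Phi\le q_\Phi<\beta<\infty$, the definition of the indices gives $\Phi(2t)\lesssim\Phi(t)$ and
\begin{equation}\label{eq:ind}
\sum_{i\le j}2^{(j-i)\alpha}\Phi(2^i)+\sum_{i>j}2^{(j-i)\beta}\Phi(2^i)\lesssim\Phi(2^j),\qquad j\in\Z.
\end{equation}

The relation $x\prec a$ is equivalent to
$\left(\begin{smallmatrix}a&x\\x^*&a\end{smallmatrix}\right)\ge0$.
It is therefore preserved by sums, integrals, $L_1$-limits and conditional expectations, by enlarging $a$, and by multiplying $x$ by a scalar of modulus at most one. Moreover,
\begin{equation}\label{eq:dom}
AuB\prec\|u\|_\infty(AA^*+B^*B).
\end{equation}
The norm of a family $(x_n)$ in $L_p(\M;\ell_\infty)$ is equivalent, within a factor $2$, to $\inf\{\|a\|_p:x_n\prec a\text{ for all }n\}$. It equals the supremum of the norms of the finite subfamilies. These spaces form a complex interpolation scale for $1\le p\le\infty$. The same facts hold for $B(\ell_2)$; see \cite[Section 2]{JX}.

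\subsection{Martingales and the dyadic shift}

Fix an even integer $L\ge4$. On a probability space $\Omega$, take the following independent random variables: $z_0$, uniform on $[0,2\pi)$; $\ell$, with law $d\ell/(\ell\log2)$ on $[2^{L/2},2^{L/2+1}]$; and Rademacher signs $\eps_k,\delta_k,\delta_k'$, $k\ge1$. Let $\G_k$ be generated by $z_0$, $\ell$ and the signs of index at most $k$, and let $\E_k$ be the conditional expectation. Write $\E'$ for integration in $\delta,\delta'$ only. Put
\[
h_k=\ell2^{-k},\qquad z_k=z_0+\sum_{i=1}^k\eps_ih_i,\qquad y=\lim_kz_k.
\]
Modulo $2\pi$, the point $y$ is uniform and independent of $\ell$ and the signs. Given $\G_k$, it is uniform on $I_k=[z_k-h_k,z_k+h_k]$. Thus, for a function $x$ on $\T$,
\[
x_k:=\E_kx(y)=\frac1{|I_k|}\int_{I_k}x,\qquad 1\le k\le L.
\]
By convention, \emph{every process has the value $0$ at time $0$}. For an adapted process $Z$, put $\Delta Z_k=Z_k-Z_{k-1}$ and
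\[
\Sh Z=\sum_{k=1}^L\eps_{k+1}\Delta Z_k.
\]
Let $H$ be the Fourier multiplier with symbol $\sgn j$. The next lemma is a periodic form of Petermichl's formula \cite{Pe}. Conditioning on $y$ always means conditioning on $y$ modulo $2\pi$.

\begin{lemma}\label{le:shift}
There is an absolute constant $\kappa$ such that $x\mapsto\kappa\,\E[\Sh x\,|\,y]$ is a Fourier multiplier whose symbol $\psi_L$ satisfies
\[
|\psi_L(j)-\sgn j|\lesssim\min(1,|j|2^{-L/2}),\qquad j\in\Z.
\]
\end{lemma}

\begin{proof}
Constants are mapped to $0$. Let $x(z)=e^{\ii jz}$ with $j\ne0$, and put $t=jh_k$. Then $x_k=e^{\ii jy}\frac{\sin t}{t}\prod_{i>k}e^{-\ii j\eps_ih_i}$. Vi\`ete's product formula gives
\[
\E[\eps_{k+1}x_k\,|\,y]=-\ii\,\frac{\sin t\,(1-\cos t)}{t^2}\,e^{\ii jy}.
\]
For $k\ge2$, replacing $x_k$ by $x_{k-1}$ multiplies this by $\cos^2t$. So the $k$th term of the shift has symbol $-\ii\,\E\psi(jh_k)$, where $\psi(t)=t^{-2}\sin^3t\,(1-\cos t)$. For $k=1$ the same holds up to $O(2^{-L})$. The full symbol is therefore
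\[
\frac{-\ii\sgn j}{\log 2}\int_{|j|2^{-L/2}}^{|j|2^{L/2}}\psi(t)\frac{dt}t+O(2^{-L}).
\]
Finally, $|\psi(t)|\lesssim\min(t^3,t^{-2})$ for $t>0$, and $\int_0^\infty\psi(t)\,dt/t=\frac{3\pi}8-\frac\pi4\ne0$.
\end{proof}

Let $\N=L_\infty(\Omega)\bar\otimes\M$. For $X\in\N$ with $\E_0X=0$, the norm $\|X\|_\BMO$ is the larger of $\sup_{k\ge1}\|\E_k|X-\E_{k-1}X|^2\|_\infty^{1/2}$ and the same quantity for $X^*$. Musat's interpolation theorem \cite{Mu} gives
\begin{equation}\label{eq:Mu}
\|X\|_q\le C_q\|X\|_\BMO^{1-2/q}\|X\|_2^{2/q},\qquad 2\le q<\infty.
\end{equation}
We also use the John--Nirenberg inequality of Junge and Musat \cite{JM}. If $\E_kX=0$ and $P$ is a $\G_k$-measurable projection, then, with an absolute constant $C$,
\begin{equation}\label{eq:JM}
\|PX\|_r\le Cr\,\|X\|_\BMO\,\nu(P)^{1/r},\qquad 2<r<\infty.
\end{equation}

\section{A factorization theorem}\label{fac}

The processes in our factorization are not martingales. We measure them through the following operations, which turn them into martingales.

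\begin{definition}
Let $J\subset\{1,\dots,L\}$ be an adapted random set, meaning that $\{k\in J\}\in\G_k$. For $k\in J$, let $k'$ be its predecessor in $J\cup\{0\}$. Let $\eta_k$ be real and $\G_{k+1}$-measurable, with $|\eta_k|\le1$ and $\E_k\eta_k=0$. The associated \emph{transform} of an adapted process $Z$ is
\[
TZ=\sum_{k=1}^L\eta_k\,d_kZ,\qquad d_kZ=\mathbf 1_{\{k\in J\}}(Z_k-Z_{k'}).
\]
\end{definition}

The $k$th term of $TZ$ is a martingale difference at time $k+1$.

\begin{lemma}\label{le:res}
Let $g\in\A$ be positive and let $Z_k=1-(1+g_k)^{-1}$. Every transform satisfies $\|TZ\|_\BMO^2\le3$ and $\|TZ\|_2^2\le2\nu(g)$. If $\tau(g(z))\le K$ for almost all $z$, then also $\E_j\sum_{k\ge j}\tau((d_kZ)^2)\lesssim K$ for all $j\ge1$.
\end{lemma}

\begin{proof}
Put $R_k=(1+g_k)^{-1}$. For stopping times $1\le\alpha\le\beta\le L$ and $h=g_\beta-g_\alpha$, the resolvent identity gives
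\[
R_\beta-R_\alpha=-R_\alpha hR_\beta=-R_\alpha hR_\alpha+R_\alpha hR_\beta hR_\alpha.
\]
Since $R_\beta^2\le R_\beta$ and $\E_\alpha h=0$, it follows that
\[
\E_\alpha(Z_\beta-Z_\alpha)^2=\E_\alpha(R_\alpha hR_\beta^2hR_\alpha)\le Z_\alpha-\E_\alpha Z_\beta.
\]
Let $\alpha_1\le\alpha_2\le\cdots$ enumerate $J\cap[j,L]$, with the value $L$ once this set is exhausted. Summing over consecutive pairs, we get
\[
\E_j\sum_{k\ge j}(d_kZ)^2\le\E_j(d_{\alpha_1}Z)^2+\E_jZ_{\alpha_1}.
\]
The right side is at most $2$, and $(d_{j-1}Z)^2\le1$. This proves the BMO bound. For $j=1$ the right side is at most $2\E_1Z_{\alpha_1}\le2g_1$, which proves the $L_2$ bound. The last assertion follows by applying $\tau$ and using $Z_k^2\le Z_k\le g_k$.
\end{proof}

Fix $f\in\A$ with $0\le f\le1$, and put $\mu=\nu(f)$. The parameters $\lambda,\lambda'$ range over $1,\frac12,\frac14,\dots$. Define
\[
a^1_k=f_k,\qquad a^\lambda_k=\sqrt\lambda\,f_k(2\lambda+f_k)^{-1}\quad(\lambda<1).
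\]
For $x=\varphi f$, where $\varphi$ is a scalar function with $|\varphi|\le1$, define
\[
\Gamma_k=\Gamma_k^{\lambda,\lambda'}=\sqrt{\lambda\lambda'}\,(\lambda+f_k)^{-1}x_k(\lambda'+f_k)^{-1}.
\]

\begin{theorem}\label{th:fac}
We have $\|\Gamma_k\|_\infty\le1$ and, in operator norm,
\begin{equation}\label{eq:fac}
x_k=\sum_{\lambda,\lambda'}a_k^\lambda\,\Gamma_k^{\lambda,\lambda'}a_k^{\lambda'}.
\end{equation}
Every transform $T$ satisfies the following estimates.
\begin{enumerate}[\rm(1)]
\item $\|Ta^\lambda\|_q\le C_q\lambda^{1/2-1/q}\mu^{1/q}$ for $2\le q<\infty$.
\item $\|T\Gamma\|_\BMO\lesssim\log L$.
\item If $\M=M_d$ and $\tr f\le1$ pointwise, then $\|T\Gamma\|_\BMO\lesssim\log(2/(\lambda\lambda'))$.
\end{enumerate}
\end{theorem}

\begin{proof}
The bound on $\Gamma_k$ follows from $x_k\prec f_k$ and $\sqrt{\lambda t}\le\lambda+t$. As $\|a_k^\lambda\|_\infty\le\sqrt\lambda$, the series converges absolutely. Telescoping gives
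\[
\sum_{\lambda\ge\lambda_0}a_k^\lambda\sqrt\lambda\,(\lambda+f_k)^{-1}=1-\lambda_0(\lambda_0+f_k)^{-1}.
\]
Since $\|\lambda_0(\lambda_0+f_k)^{-1}f_k^{1/2}\|_\infty\le\sqrt{\lambda_0}$, we obtain \eqref{eq:fac}.

For $\lambda<1$, Lemma \ref{le:res} with $g=f/(2\lambda)$ gives $\|Ta^\lambda\|_\BMO\lesssim\sqrt\lambda$ and $\|Ta^\lambda\|_2^2\lesssim\mu$. For $\lambda=1$ these bounds follow from the orthogonality of martingale increments and $f^2\le f\le1$. Now \eqref{eq:Mu} proves (1).

For (2) and (3), consider the $2\times2$ matrix function
\[
g(\theta)=\begin{pmatrix}f/\lambda&\theta x/\sqrt{\lambda\lambda'}\\ \theta x^*/\sqrt{\lambda\lambda'}&f/\lambda'\end{pmatrix},
\qquad Z_k(\theta)=1-(1+g_k(\theta))^{-1}.
\]
For real $\theta\in[-1,1]$ we have $g(\theta)\ge0$, so $\|TZ(\theta)\|_\BMO\le\sqrt3$ by Lemma \ref{le:res}. Positivity also shows that
\[
1+g_k(\theta)=(1+g_k(0))^{1/2}(1+\theta W_k)(1+g_k(0))^{1/2}
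\]
for a contraction $W_k$. Thus $Z_k$ is analytic in the unit disc, and $\|(1+g_k(\theta))^{-1}\|_\infty\le2$ for $|\theta|\le1/2$. The upper right entry of $Z_k'(0)$ is $\Gamma_k$.

Let $K=\sup_{|\theta|\le1/2}\|TZ(\theta)\|_\BMO$ and $n=\lceil\log_2(2+K)\rceil$. On $[-1/4,1/4]$, the Taylor polynomial of degree $n$ approximates $TZ(\theta)$ within $K2^{-n}\le1$. So this polynomial is bounded there by $3$. Bernstein's inequality for algebraic polynomials bounds its derivative at $0$ by $12n$. Hence
\[
\|T\Gamma\|_\BMO\lesssim\log(2+K).
\]
Since $\|Z_k(\theta)\|_\infty\le3$, we always have $K\lesssim L$, which proves (2).

In case (3), the resolvent identity gives the pointwise Hilbert--Schmidt estimate $\|d_kZ(\theta)\|_2\le4\|d_kg(\theta)\|_2$. The martingale $g_k(\theta)$ is bounded in Hilbert--Schmidt norm by $C/(\lambda\lambda')$. Orthogonality of its increments gives $K\lesssim1/(\lambda\lambda')$, which proves (3).
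\end{proof}

We next express the shift of a product through products of transforms. For an adapted set $J$, let $\widetilde Z_k$ be the value of $Z$ at the last element of $J\cup\{0\}$ not exceeding $k$. For adapted processes $a,\Gamma,b$, put
\[
\Sh_J(a,\Gamma,b)=\sum_{k=1}^L\eps_{k+1}\big(\Delta a_k\,\widetilde\Gamma_k\widetilde b_k+\widetilde a_{k-1}\Delta\Gamma_k\,\widetilde b_k+\widetilde a_{k-1}\widetilde\Gamma_{k-1}\Delta b_k\big).
\]
When $J=\{1,\dots,L\}$, this equals $\Sh(a\Gamma b)$.

\begin{lemma}\label{le:sep}
Suppose that $\#J<2^m$ and that $J,a,\Gamma,b$ do not depend on $\delta,\delta'$. There are $3m^2$ triples of transforms, depending only on $J$ and $m$, such that
\[
\Sh_J(a,\Gamma,b)=m^2\sum_{(T,T',T'')}\E'\big[\,Ta\cdot T'\Gamma\cdot T''b\,\big].
\]
If $J$ is deterministic, so are the sets that define these transforms.
\end{lemma}

\begin{proof}
Enumerate $J$ as $\alpha_1<\alpha_2<\cdots$ and put $\alpha_0=0$. For $t\ge1$, let $t^-$ be $t$ minus the largest power of $2$ dividing $t$. Set
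\[
\mathbf Z=\sum_t\delta_{\alpha_t+1}(Z_{\alpha_t}-Z_{\alpha_{t^-}}).
\]
The terms with $t-t^-=2^l$ form a transform of $Z$ associated with the set $\{\alpha_t:2^l\mid t\}$. So $\mathbf Z$ is a sum of $m$ transforms.

For $t=\#(J\cap[1,k])$, let $\chi_k$ be the sum of $\delta_{\alpha_u+1}$ over the positive terms $u$ of the sequence $t,t^-,t^{--},\dots$. Then $|\chi_k|\le m$, and telescoping gives $\E'[\chi_k\mathbf Z]=\widetilde Z_k$. Define $\mathbf Z'$ and $\chi_k'$ in the same way from $\delta'$. By independence,
\[
\sum_k\eps_{k+1}\Delta a_k\,\widetilde\Gamma_k\widetilde b_k
=\E'\Big[\Big(\sum_k\eps_{k+1}\chi_k\chi_k'\,\Delta a_k\Big)\mathbf\Gamma\,\mathbf b'\Big].
\]
The coefficient $\eps_{k+1}\chi_k\chi_k'$ is $\G_{k+1}$-measurable and has mean zero given $\G_k$. The sum in parentheses is therefore $m^2$ times a transform of $a$. Expanding $\mathbf\Gamma$ and $\mathbf b'$ produces $m^2$ triples. The other two sums in $\Sh_J$ are treated identically, with $\chi_{k-1}$ or $\chi_{k-1}'$ for a factor evaluated at time $k-1$.
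\end{proof}

\section{An estimate for all frequencies}\label{freq}

Keep $f,\mu,\lambda,\lambda'$ as above, and let $2^{m-1}\le L<2^m$. Write $x_k(n)$ and $\Gamma_k(n)$ for the processes obtained from $\varphi(z)=e^{-\ii nz}$.

There are exponentially many relevant frequencies in terms of $L$, so a union bound over $n$ is too costly. We localize \eqref{eq:JM} to projections whose total trace is only polynomial in $L$. The grouping of frequencies follows Fefferman \cite{F2}, and the use of binary decompositions to obtain logarithmic bounds is as in Bourgain \cite{Bo}.

\begin{proposition}\label{pr:freq}
Let $T$ be a transform whose set $J$ is deterministic, and let $r\ge m$. There are positive $b,b'\in L_r(\N)$ such that
\[
T\Gamma(n)=u_n+v_nb+b'w_n\qquad\text{for all }n\in\Z,
\]
where, with absolute constants,
\[
\|u_n\|_\infty+\|v_n\|_\infty+\|w_n\|_\infty\lesssim m,\qquad
\|b\|_r+\|b'\|_r\lesssim m^2r\Big(\frac\mu{\lambda\lambda'}\Big)^{1/r}.
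\]
\end{proposition}

\begin{proof}
\emph{Step 1: the projections.} Since $|z-y|\le2h_i$ on $I_i$, we have
$x_i(n)-e^{\ii(n'-n)y}x_i(n')\prec2h_i|n-n'|f_i$. Consequently,
\begin{equation}\label{eq:mod}
\|\Gamma_i(n)-e^{\ii(n'-n)y}\Gamma_i(n')\|_\infty\le4|n-n'|2^{L/2-i}.
\end{equation}
Let $\mathcal D_k$ be the partition of $\Z$ into dyadic intervals of cardinality $\max(1,2^{k-L/2})$, and let $\omega_k(n)\in\mathcal D_k$ contain $n$. Choose a power of two $\sigma\in[1/(2L),1/L]$. Put $\Lambda_i=s_i\Z$, where $s_i=\max(1,\sigma2^{i-L/2})$.

Periodize $f\mathbf 1_{I_i}$ with period $2\pi/s_i$. Parseval's identity and the Cauchy--Schwarz inequality give, pointwise on $\Omega$,
\[
\sum_{n\in\Lambda_i}\tau(|x_i(n)|^2)\le\Big(1+\frac{\pi}{s_ih_i}\Big)\frac1{|I_i|}\int_{I_i}\tau(f^2).
\]
As $s_ih_i\ge\sigma$, it follows that $\sum_{n\in\Lambda_i}\|\Gamma_i(n)\|_2^2\lesssim L\mu/(\lambda\lambda')$.

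For $\omega\in\mathcal D_k$, let $P_k(\omega)$ be the supremum of the projections
\[
\mathbf 1_{(\sigma,\infty)}(|\Gamma_i(n')|),\quad \mathbf 1_{(\sigma,\infty)}(|\Gamma_i(n')^*|),\qquad 1\le i\le k,\quad n'\in\Lambda_i\cap\omega.
\]
It is $\G_k$-measurable. By Chebyshev's inequality,
\begin{equation}\label{eq:count}
\sum_{\omega\in\mathcal D_k}\nu(P_k(\omega))\lesssim L^4\mu/(\lambda\lambda').
\end{equation}

Fix $n$ and write $P_k=P_k(\omega_k(n))$, with $P_0=0$. These projections increase. Put $q_k=P_k-P_{k-1}$ and $q_U=\sum_{k\in U}q_k$. Apply \eqref{eq:mod} with $n'$ the largest point of $\Lambda_i$ not exceeding $n$; this point lies in $\omega_i(n)$. We obtain $\|\Gamma_i(n)-P_k\Gamma_i(n)P_k\|_\infty\lesssim\sigma$ for $i\le k$.

Set $e_i(n)=\eta_id_i\Gamma(n)$. Up to an operator of norm $O(1)$, the transform $T\Gamma(n)$ thus equals
\begin{equation}\label{eq:tri}
\sum_iP_ie_i(n)P_i=\sum_{u,j}q_u\Big(\sum_{i\ge\max(u,j)}e_i(n)\Big)q_j.
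\end{equation}
We show that the part $u\le j$ has the form $u_n+v_nb$. The same argument, applied to adjoints, treats the part $u>j$ and produces $b'w_n$.

\emph{Step 2: rectangles.} Partition $\{(u,j):1\le u\le j\le L\}$ into at most $3L$ rectangles $U\times U'$ as follows. The diagonal singletons form one generation. For each dyadic subinterval of $[0,2^m)$ of length at least $2$, take its left half times its right half, both intersected with $[1,L]$; intervals of equal length form a generation. There are $m+1$ generations, and always $\max U\le\min U'$. Within a generation the sets $U$ are disjoint, and so are the sets $U'$.

Let $k=\min U'$. The contribution of $U\times U'$ to \eqref{eq:tri} is
\[
q_UP_k\sum_{i\ge k}e_i(n)\,q_{U'\cap[1,i]}.
\]
It vanishes if $J\cap[k,L]$ is empty. Otherwise let $i_0$ be the first element of this set. The term $i=i_0$ has norm at most $2$, and the later terms involve only $\Gamma_i(n)$ with $i\ge k$.

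Let $\omega=\omega_{k-1}(n)$ and $n_\omega=\min\omega$. By \eqref{eq:mod}, we may replace $n$ by $n_\omega$ in these later terms, up to a phase and a total error $\lesssim\sum_{i\ge k}2^{k-i}\lesssim1$. The contribution is therefore
\begin{equation}\label{eq:block}
q_U\big(O(1)+e^{\ii(n_\omega-n)y}Y_{U',\omega}\big)q_{U'},\qquad
Y_{U',\omega}=P_k\sum_{i>i_0}e_i(n_\omega)\,q_{U'\cap[1,i]}.
\end{equation}
The interval $\omega$ determines $P_j$ for every $j\ge k-1$. Hence $Y_{U',\omega}$ depends on $n$ only through $\omega$.

\emph{Step 3: the norm of a block.} Decompose the condition $j\le i$ in $Y_{U',\omega}$ by the same rectangles, now written $V\times V'$. One generation contributes $\sum P_k(\sum_{i\in V',\,i>i_0}e_i(n_\omega))q_{V\cap U'}$. Attach an independent sign $\theta_V$ to each of its rectangles. This contribution is the average over $\theta$ of
\[
P_k\Big(\sum_V\theta_V\sum_{i\in V',\,i>i_0}e_i(n_\omega)\Big)\Big(\sum_V\theta_Vq_{V\cap U'}\Big).
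\]
The last factor is a contraction. The middle factor is a transform of $\Gamma(n_\omega)$ annihilated by $\E_k$. By \eqref{eq:JM} and Theorem \ref{th:fac}(2), summed over the generations,
\[
\|Y_{U',\omega}\|_r\lesssim m^2r\,\nu(P_k)^{1/r}.
\]
Define $b$ by $b^r=\sum|Y_{U',\omega}|^r$, the sum being over all rectangles and all $\omega\in\mathcal D_{k-1}$. Each interval of $\mathcal D_k$ contains at most two intervals of $\mathcal D_{k-1}$. So \eqref{eq:count} gives $\|b\|_r\lesssim m^2r(L^5\mu/(\lambda\lambda'))^{1/r}$, and $L^{5/r}\le32$.

\emph{Step 4: summation.} Fix $n$ and one generation. By orthogonality of the $q_U$ and of the $q_{U'}$, the $O(1)$ terms in \eqref{eq:block} add up to an operator of norm $O(1)$. The sum $G$ of the remaining terms satisfies $G^*G\le\sum|Y_{U',\omega}|^2$. These summands have orthogonal supports, so
\[
\Big(\sum|Y_{U',\omega}|^2\Big)^{r/2}=\sum|Y_{U',\omega}|^r\le b^r.
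\]
Operator monotonicity of $t^{2/r}$ yields $G^*G\le b^2$. Thus $G=vb$ for a contraction $v$. Adding the $m+1$ generations finishes the proof.
\end{proof}

\section{$\Phi$-moment Carleson--Hunt inequalities}\label{phi}

Let $F_R$ be the Fej\'er kernel, with Fourier coefficients $(1-|j|/R)_+$. Put $H_nf=e^{\ii n\cdot}H(e^{-\ii n\cdot}f)$. Then
\begin{equation}\label{eq:SH}
2S_nf(y)=H_{-n}f(y)-H_nf(y)+\hat f(n)e^{\ii ny}+\hat f(-n)e^{-\ii ny}.
\end{equation}
If $f\ge0$, every Fourier coefficient satisfies $\hat f(j)\prec\hat f(0)$.

As in Cadilhac and Ricard's form of the Marcinkiewicz theorem \cite{CR}, we first construct one majorant that works at two exponents.

\begin{lemma}\label{le:restr}
Let $1<p_0<p_1<\infty$, $N\ge16$, $0\le f\le1$ and $\mu=\nu(f)$. There is $a\ge0$ such that $S_nf\prec(\log\log N)^8a$ for $n\le N$, and $\|a\|_p\lesssim\mu^{1/p}$ for both $p=p_0$ and $p=p_1$.
\end{lemma}

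\begin{proof}
For $n\le N$ we have $S_nf=2S_n(F_{2N}*f)-S_n(F_N*f)$. We may therefore assume that $f$ has degree less than $2N$. Let $L$ be the least even integer with $2^{L/2}\ge N^2$, so that $m\lesssim\log\log N$. By Lemma \ref{le:shift}, for $|n|\le N$,
\[
H_nf-\kappa e^{\ii ny}\,\E[\Sh x(n)\,|\,y]\prec C\hat f(0).
\]
Also $\|\hat f(0)\|_p\le\mu^{1/p}$. In view of \eqref{eq:SH}, it suffices to dominate all $\Sh x(n)$ by one operator whose $L_p(\N)$ norm is $\lesssim m^8\mu^{1/p}$ for $p=p_0,p_1$.

Put $c=\frac12-\frac1{2p_0}$ and $r=\max(m,4p_1,2/c)$, so that $r\lesssim m$. Apply \eqref{eq:fac} and Lemma \ref{le:sep} with $J=\{1,\dots,L\}$. For fixed $\lambda,\lambda'$ and a fixed triple of transforms, set
\[
A=\lambda^{-c}\,Ta^\lambda,\qquad B=(\lambda')^{-c}\,T''a^{\lambda'}.
\]
By Theorem \ref{th:fac}(1), $\|A\|_q+\|B\|_q\lesssim\mu^{1/q}$ for $q=2p_0$ and $q=4p_1$, hence uniformly between these values. After rescaling $b$ and $b'$, Proposition \ref{pr:freq} gives
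\[
Ta^\lambda\cdot T'\Gamma(n)\cdot T''a^{\lambda'}=Cm^4(\lambda\lambda')^{c-1/r}A(u_n+v_nb+b'w_n)B,
\]
with contractions $u_n,v_n,w_n$ and $\|b\|_r,\|b'\|_r\le\mu^{1/r}$. By \eqref{eq:dom},
\[
A(u_n+v_nb+b'w_n)B\prec2AA^*+2B^*B+B^*b^2B+A(b')^2A^*.
\]
The right side does not depend on $n$. H\"older's inequality with $1/q=1/(2p)-1/r$ bounds its $L_p$ norm by $C\mu^{1/p}$ for $p=p_0,p_1$. Lemma \ref{le:sep} contributes a further factor $3m^4$. The sum over $\lambda,\lambda'$ converges because $c-1/r\ge c/2$.
\end{proof}

\begin{theorem}\label{th:Phi}
Let $\Phi$ be an Orlicz function with $1<p_\Phi\le q_\Phi<\infty$. For every $f\in L_\Phi(\A)$ and $N\ge16$ there is a positive $a\in L_\Phi(\A)$ such that
\[
S_nf\prec(\log\log N)^8a\quad(0\le n\le N),\qquad \nu(\Phi(a))\le C_\Phi\,\nu(\Phi(|f|)).
\]
In particular, for every $1<p<\infty$,
\[
\|(S_nf)_{n\le N}\|_{L_p(\A;\ell_\infty)}\le C_p(\log\log N)^8\|f\|_p.
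\]
\end{theorem}

\begin{proof}
Splitting $f$ into four positive parts, we may assume $f\ge0$. Choose
\[
1<p_0<\alpha<p_\Phi\le q_\Phi<\beta<p_1<\infty.
\]
Write $f=\sum_{j\in\Z}2^jf^{(j)}$, where $f^{(j)}=\min(1,(2^{-j}f-1)_+)$. Then $\nu(f^{(j)})\le\mu_j:=\nu(\mathbf 1_{(2^j,\infty)}(f))$. Let $a_j$ be the majorant that Lemma \ref{le:restr} assigns to $f^{(j)}$, and put $a=\sum_j2^ja_j$. This series converges in $L_{p_0}$, because $f\in L_\alpha$ and $\nu$ is finite. The required domination follows by summation.

Split the series at $j=i$. Chebyshev's inequality, followed by H\"older's inequality for sums, gives
\begin{align*}
\nu(\mathbf 1_{(2^i,\infty)}(a))
&\lesssim\Big(\sum_{j\ge i}2^{j-i}\mu_j^{1/p_0}\Big)^{p_0}+\Big(\sum_{j<i}2^{j-i}\mu_j^{1/p_1}\Big)^{p_1}\\
&\lesssim\sum_{j\ge i}2^{(j-i)\alpha}\mu_j+\sum_{j<i}2^{(j-i)\beta}\mu_j.
\end{align*}
Multiply by $\Phi(2^i)$ and sum over $i$. By \eqref{eq:ind},
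\[
\nu(\Phi(a))\lesssim\sum_j\Phi(2^j)\mu_j\lesssim\nu(\Phi(f)).\qedhere
\]
\end{proof}

A sequence $x_n$ converges to $x$ \emph{bilaterally almost uniformly} if $\|e(x_n-x)e\|_\infty\to0$ for projections $e$ with $\nu(1-e)$ arbitrarily small.

\begin{corollary}
Let $1<p<\infty$ and $f\in L_p(\A)$.
\begin{enumerate}[\rm(1)]
\item There is $a\ge0$ with $\|a\|_p\lesssim\|f\|_p$ and $S_nf\prec(\log\log n)^9a$ for all $n\ge16$.
\item If $\|f(\cdot+t)-f\|_p=O\big((\log\log(1/|t|))^{-9}\big)$ as $t\to0$, then $S_nf\to f$ bilaterally almost uniformly.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $N_j=\lfloor\exp\exp2^j\rfloor$ for $j\ge1$. For (1), take a constant multiple of $\sum_j2^{-j}a_j$, where $a_j$ is given by Theorem \ref{th:Phi} with $N=N_j$.

For (2), Jackson's theorem lets us write $f=\sum_jg_j$, where $g_j$ has degree at most $N_j$ and $\|g_j\|_p=O(2^{-9j})$. The sequence $(S_ng_j-g_j)_n$ is finitely supported and has maximal norm $O(2^{-j})$. Hence $(S_nf-f)_n$ lies in the closure of the finitely supported sequences in $L_p(\A;\ell_\infty)$. This implies the stated convergence \cite[Section 6]{JX}.
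\end{proof}

\begin{corollary}
Let $\T^k_\theta$ be a quantum torus with generators $U_1,\dots,U_k$, and let $D_nx=\sum_{|j|_\infty\le n}\hat x(j)U^j$. For $1<p<\infty$ and $N\ge16$,
\[
\|(D_nx)_{n\le N}\|_{L_p(\T^k_\theta;\ell_\infty)}\le C_{p,k}(\log\log N)^8\|x\|_p.
\]
\end{corollary}

\begin{proof}
We use Fefferman's reduction \cite{F1} and transference as in \cite{CXY}. Partition $\Z^k$ according to the first index $i$ with $|j_i|=|j|_\infty$. The indicator of each piece is a polynomial in indicators of half-spaces $\{\pm j_i\pm j_l\ge0\}$. These half-spaces define Riesz projections for trace-preserving circle actions, which are bounded because $L_p$ is UMD. So we may assume that $x$ has spectrum in the $i$th piece.

Let $\pi_z$ rotate $U_i$ by $e^{\ii z}$, and put $f(z)=\pi_z(x)$. Then $S_nf(z)=\pi_z(D_nx)$. If $a$ dominates these functions, then $\int_\T\pi_{-z}(a(z))$ dominates the $D_nx$ and has no larger $L_p$ norm.
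\end{proof}

\section{Carleson--Hunt inequalities in Schatten classes}\label{sch}

Write $Y_s=L_s(B(\ell_2);\ell_\infty)$. Up to a factor $2$, the norm of a sequence in $Y_s$ is the infimum of the $\Sc_s$ norms of its majorants.

\begin{theorem}\label{th:Sch}
Let $1<p<\infty$ and $1\le r<s\le\infty$. For every $f\in L_p(\T;\Sc_r)$,
\[
\|(S_nf)_{n\ge0}\|_{L_p(\T;Y_s)}\le C_{p,r,s}\|f\|_{L_p(\T;\Sc_r)}.
\]
Moreover, $\|(S_nf(y)-f(y))_{n\ge N}\|_{Y_s}\to0$ as $N\to\infty$, for almost every $y$.
\end{theorem}

In the next two lemmas, $f:\T\to M_d$ is positive, $\tr f\le1$ pointwise, and $\mu=\int_\T\tr f>0$. No constant depends on $d$. We first treat finitely many multipliers, with no restriction on the number of scales.

\begin{lemma}\label{le:finite}
Let $1<s\le p<\infty$, $\epsilon>0$ and $N\ge2$. Let $x^{(i)}=\varphi_if$ with $|\varphi_i|\le1$, for $1\le i\le N$. Then $Hx^{(i)}=u_i+v_i$, where $u_i\prec a$ for one function $a$, and
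\[
\|a\|_{L_p(\Sc_s)}\lesssim N^\epsilon\mu^{1/p},\qquad\sum_i\|v_i\|_{L_p(\Sc_2)}\lesssim N^{-1}\mu^{1/p}.
\]
\end{lemma}

\begin{proof}
As $L\to\infty$, Lemma \ref{le:shift} gives $\kappa\E[\Sh x^{(i)}|y]\to Hx^{(i)}$ in $L_2(\Sc_2)$. By the Hilbert-valued Burkholder--Gundy inequality, these functions are bounded in every $L_q(\Sc_2)$, $q<\infty$. So the convergence also holds in $L_p(\Sc_2)$. It therefore suffices to decompose $\Sh x^{(i)}$ on $\Omega$, with bounds independent of $L$.

Fix $\lambda,\lambda'$. Put $\vartheta=\lambda\lambda'$ and $\gamma=(\vartheta/N)^5$, and let $\Gamma^{(i)}$ be the middle factor of $x^{(i)}$.

\emph{Choice of times.} The martingale $X_k=(f_k,x^{(1)}_k,\dots,x^{(N)}_k)$ takes values in a Hilbert sum of copies of $\Sc_2$. It satisfies $\|X_L\|_{L_q}\lesssim\sqrt N\mu^{1/q}$ for all $q\ge1$. Starting from $X_0=0$, stop each time $X$ has moved by more than $\gamma$ since the previous stop. By orthogonality, the expected number of stops is $\lesssim N\mu\gamma^{-2}$.

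Let $J$ consist of the first $\lceil N\gamma^{-2-2p}\rceil$ stops. The event $\Omega_0$ that there are more stops has probability $\lesssim\gamma^{2p}\mu$. Lemma \ref{le:sep} applies to $J$ with $m\lesssim\log(N/\vartheta)$.

\emph{The error.} By the resolvent identity, each process $Z$ among $a^\lambda,a^{\lambda'},\Gamma^{(i)}$ satisfies, pointwise,
\begin{equation}\label{eq:lip}
\|Z_k-Z_l\|_2\lesssim\vartheta^{-2}\big(\|f_k-f_l\|_2+\|x_k^{(i)}-x_l^{(i)}\|_2\big).
\end{equation}
These processes are contractions, so $\|Z_k-\widetilde Z_k\|_\infty\lesssim\vartheta^{-2}(\gamma+\mathbf 1_{\Omega_0})$ pointwise. Hence the martingale
\[
\Sh(a^\lambda\Gamma^{(i)}a^{\lambda'})-\Sh_J(a^\lambda,\Gamma^{(i)},a^{\lambda'})
\]
has square function at most $C\vartheta^{-4}(\gamma+\mathbf 1_{\Omega_0})(\sum_k|\Delta X_k|^2)^{1/2}$. By the Burkholder--Gundy and Cauchy--Schwarz inequalities, its norm in $L_p(\Sc_2)$ is $\lesssim\vartheta^{-4}\gamma\sqrt N\mu^{1/p}$. The sum of these errors over $i,\lambda,\lambda'$ is $\lesssim N^{-1}\mu^{1/p}$. They form the terms $v_i$.

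\emph{The main term.} Put $c=\frac12-\frac1{2s}$. Choose $\rho>\max(2p,8/c,2/\epsilon)$, and define $q$ by $2/q+1/\rho=1/p$. Then $q\ge2s$.

For any transform, the scalar sum $Q=\sum_k\tr(d_ka^\lambda)^2$ has mean $\lesssim\mu$, and its conditional tails $\E_j\sum_{k\ge j}\tr(d_ka^\lambda)^2$ are bounded by an absolute constant. This follows from the proof of Lemma \ref{le:res} when $\lambda<1$, and from orthogonality when $\lambda=1$. Garsia's classical inequality $\E Q^{l}\le Cl\,\E Q^{l-1}$ then gives $\E Q^{q/2}\lesssim\mu$. Therefore $\|Ta^\lambda\|_{L_q(\Sc_2)}\lesssim\mu^{1/q}$. Combining this with Theorem \ref{th:fac}(1) by H\"older's inequality, we obtain
\begin{equation}\label{eq:outer}
\|Ta^\lambda\|_{L_q(\Sc_{2s})}\lesssim\lambda^c\mu^{1/q}.
\end{equation}

By \eqref{eq:lip}, $\|T'\Gamma^{(i)}\|_{L_2(\Sc_2)}\lesssim\vartheta^{-2}\mu^{1/2}$. Let $G$ be the pointwise maximum over $i$ of the operator norm of $T'\Gamma^{(i)}$. Theorem \ref{th:fac}(3) and \eqref{eq:Mu} give
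\begin{equation}\label{eq:inner}
\|G\|_{L_\rho(\Omega)}\le\Big(\sum_i\|T'\Gamma^{(i)}\|_{L_\rho(\Sc_\rho)}^\rho\Big)^{1/\rho}\lesssim\log(2/\vartheta)\,(N\vartheta^{-4}\mu)^{1/\rho}.
\end{equation}
With $A=\lambda^{-c}Ta^\lambda$ and $B=(\lambda')^{-c}T''a^{\lambda'}$, we have, for every $i$,
\[
Ta^\lambda\cdot T'\Gamma^{(i)}\cdot T''a^{\lambda'}\prec\vartheta^cG\,(AA^*+B^*B).
\]
Apply $\E'$ and sum as in Lemma \ref{le:sep}. By \eqref{eq:outer} and \eqref{eq:inner}, the resulting majorant has norm in $L_p(\Sc_s)$ at most
\[
C\sum_{\lambda,\lambda'}\log^5(N/\vartheta)\,N^{1/\rho}\vartheta^{c-4/\rho}\mu^{1/p}\lesssim N^\epsilon\mu^{1/p}.\qedhere
\]
\end{proof}

We now reduce all frequencies to finitely many multipliers. The selection of rectangles is modelled on \cite{F2,LT}. To count them we use the variational Carleson theorem of Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW}. Let
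\[
V_\varrho f(y)=\sup\Big(\sum_l\Big\|\sum_{j\in\omega_l}\hat f(j)e^{\ii jy}\Big\|_2^\varrho\Big)^{1/\varrho},
\]
where the supremum is over families of disjoint finite intervals $\omega_l\subset\Z$. Then
\begin{equation}\label{eq:var}
\|V_\varrho f\|_q\lesssim\|f\|_{L_q(\Sc_2)},\qquad \varrho>2,\quad \varrho'<q<\infty.
\end{equation}
For scalar functions this is their theorem, applied to the two Riesz projections of $f$. The Hilbert-valued case follows by pairing $f$ with a Gaussian vector and using the equivalence of Gaussian moments.

\begin{lemma}\label{le:reduce}
Let $1<p<\infty$. There is $c_p>0$ with the following property. For every $N\ge2$ there are functions $x^{(i)}=\varphi_if$, $1\le i\le N$, with $|\varphi_i|\le1$, and a scalar function $e$ with $\|e\|_p\lesssim N^{-c_p}\mu^{1/p}$. For almost every $y$ and every $n\in\Z$, either $\|H_nf(y)\|_2\le e(y)$, or
\[
\big\|H_nf(y)-\zeta\,(Hx^{(i)}-F_R*Hx^{(i)})(y)-K*f(y)\big\|_2\le e(y).
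\]
Here $i$, the integer $R\ge1$, the unimodular number $\zeta$ and the scalar kernel $K$ depend on $(y,n)$, and $|K(t)|\lesssim R(1+R|t|)^{-2}$ for $|t|\le\pi$.
\end{lemma}

\begin{proof}
Fix $1<p_0<p$ and $\varrho>\max(2,p_0')$. Put $V=V_\varrho f$ and $\eta=N^{-1/(2\varrho+2)}$. By \eqref{eq:var}, $\|V\|_q\lesssim\mu^{1/q}$ for $q=p_0,\ 2p,\ \varrho$. Define
\[
B_{n,R}(y)=\sum_j\sgn(j-n)\Big(1-\frac{|j-n|}R\Big)_+\hat f(j)e^{\ii jy}.
\]
Then $B_{n,1}=0$, and $B_{n,R}\to H_nf$ almost everywhere as $R\to\infty$. Summation by parts bounds $\|B_{n,R}(y)\|_2$ by a constant times the largest norm of a Fourier sum at $y$ over a subinterval of $(n-R,n+R)$. In particular $\|B_{n,R}\|_2\lesssim V$. The function $|t|(1-|t|)_+$ has an integrable Fourier transform and $\|f\|_2\le1$ pointwise. Differentiating $e^{-\ii ny}B_{n,R}(y)$ therefore shows that $\|B_{n,R}(\cdot)\|_2$ is Lipschitz with constant $\lesssim R$.

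A \emph{tile} of scale $k\ge0$ is a pair $(I,\omega)$, where $I$ is a dyadic arc of measure $2^{-k}$ and $\omega\subset\Z$ is a dyadic interval of cardinality $2^k$. Call it \emph{active} if $\|B_{n,2^k}(y)\|_2>\eta$ for some $y\in I$ and $n\in\omega$. Since $\hat f(j)\to0$, each scale has finitely many active tiles. List the active tiles by increasing scale. Select a tile whenever $I\times3\omega$ is disjoint from the corresponding rectangles of all tiles selected before it.

By the Lipschitz bound, each active tile has a subset of $I$, of measure $\gtrsim\eta|I|$, on which some Fourier sum over a subinterval of $3\omega$ has norm $\gtrsim\eta$. Disjointness gives
\begin{equation}\label{eq:tops}
\sum_{\text{selected}}|I|\lesssim\eta^{-\varrho-1}\int_\T V^\varrho\lesssim N^{1/2}\mu.
\end{equation}

In the same order, give each selected tile the least positive integer colour not used by an earlier selected tile $(I',\omega')$ with $3I'\cap3I\ne\emptyset$. Note that $I\subset7I'$ for every such earlier tile. Let $W$ be the union of the arcs of colour greater than $N$. On $W$ we have $\sum_{\text{selected}}\mathbf 1_{7I'}\ge N$, so $|W|\lesssim N^{-1/2}\mu$ by \eqref{eq:tops}. Put
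\[
\varphi_i(z)=\sum_{(I,\omega)\text{ of colour }i}\mathbf 1_{3I}(z)e^{-\ii(\min\omega)z},
\qquad e=C\min(\eta,V)+CV\mathbf 1_W.
\]
Then $|\varphi_i|\le1$ and $\|e\|_p\lesssim(\eta^{1-p_0/p}+N^{-1/(4p)})\mu^{1/p}$.

If $y\in W$, or if no active tile contains $(y,n)$, the first alternative holds. Otherwise take the active tile $(I,\omega)$ of least scale $k$ that contains $(y,n)$. Then $k\ge1$, and $R=2^{k-1}$ satisfies $\|B_{n,R}(y)\|_2\le e(y)$. By construction, some selected tile $(I',\omega')$ of scale at most $k$ has $I\subset I'$ and $3\omega\cap3\omega'\ne\emptyset$. Its colour $i$ is at most $N$, and $n'=\min\omega'$ satisfies $|n-n'|\le8R$.

The multiplier $\sgn(j)\min(1,|j|/R)$ has the principal value kernel
\[
D_R(t)=\frac{\ii\sin Rt}{2R\sin^2(t/2)},\qquad |D_R(t)|\lesssim\min\Big(\frac1{|t|},\frac1{Rt^2}\Big).
\]
Consequently,
\[
H_nf(y)-B_{n,R}(y)-e^{\ii n'y}(Hx^{(i)}-F_R*Hx^{(i)})(y)=K*f(y),
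\]
where $K(t)=D_R(t)\big(e^{\ii nt}-e^{\ii n'y}\varphi_i(y-t)\big)$. For $|t|\le\pi/R$ we have $y-t\in3I'$, so the bracket equals $e^{\ii nt}-e^{\ii n't}=O(R|t|)$. Elsewhere the bracket is at most $2$ in modulus. This proves the bound on $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Sch}]
We may assume $s<\infty$. By density, it suffices to treat matrix-valued functions and finitely many indices $n$, with uniform constants.

We need one standard fact about the Poisson kernels $P_u$, $0<u<1$:
\begin{equation}\label{eq:HL}
\|(P_u*a)_u\|_{L_p(\T;Y_{s_0})}\lesssim\|a\|_{L_p(\T;\Sc_{s_0})},\qquad 1<p,s_0<\infty.
\end{equation}
For $p=s_0$ this is the noncommutative maximal theorem \cite{Me,JX}. The other values of $p$ follow from the vector-valued Calder\'on--Zygmund theorem \cite{BCP}, since $\sup_u|P_u'(t)|\lesssim t^{-2}$.

Suppose first that $r=1$ and that $f$ is as in the two lemmas. Fix $1<s_0<\min(s,p)$. Apply Lemma \ref{le:reduce} with $N=2^j$, and then Lemma \ref{le:finite} with exponent $s_0$. The kernels $F_R$ and $|K|$ are bounded by a constant times a Poisson kernel. Hence each term $\zeta(u_i-F_R*u_i)(y)+K*f(y)$ is dominated by $C(a+P_u*a+P_u*f)(y)$ for some $u$. We estimate these terms by \eqref{eq:HL}, and the terms involving $v_i$ by the scalar Hardy--Littlewood inequality. This gives $(H_nf)_n=U^j+V^j$ with
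\[
\|U^j\|_{L_p(Y_{s_0})}\lesssim2^{\epsilon j}\mu^{1/p},\qquad\|V^j\|_{L_p(Y_\infty)}\lesssim2^{-cj}\mu^{1/p}.
\]
Here $c=\min(c_p,1)$ does not depend on $\epsilon$.

Write $1/s=(1-\theta)/s_0$. Since $U^{j+1}-U^j=V^j-V^{j+1}$, interpolation yields
\[
\|U^{j+1}-U^j\|_{L_p(Y_s)}\lesssim2^{(\epsilon-c\theta)j}\mu^{1/p}.
\]
Choose $\epsilon<c\theta$ and sum over $j$. As $V^j\to0$, this and \eqref{eq:SH} give $\|(S_nf)_n\|_{L_p(Y_s)}\lesssim\mu^{1/p}$.

Splitting into four positive parts, we get the bound $C|E|^{1/p}$ whenever $\|f(\cdot)\|_1\le\mathbf 1_E$. Thus $f\mapsto(S_nf)_n$ maps $L_{p,1}(\T;\Sc_1)$ into $L_p(\T;Y_s)$ for every $1<p<\infty$. Real interpolation in $p$, with $s$ fixed, proves the inequality for $r=1$.

Now let $r>1$. The theorem of Hyt\"onen and Lacey \cite{HL} bounds $\sup_n\|S_nf(\cdot)\|_{r_1}$ in $L_p$ by $C\|f\|_{L_p(\Sc_{r_1})}$, for $1<p,r_1<\infty$. So our operator maps $L_p(\Sc_{r_1})$ into $L_p(Y_\infty)$. Interpolate this with the bound from $L_p(\Sc_1)$ to $L_p(Y_{s_0})$. For $r_1>r$ we obtain a bound from $L_p(\Sc_r)$ to $L_p(Y_{s_1})$, where
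\[
\frac1r=1-\theta+\frac\theta{r_1},\qquad\frac1{s_1}=\frac{1-\theta}{s_0}.
\]
As $r_1\to\infty$ and $s_0\to1$, we have $s_1\to r$. We can therefore arrange $s_1\le s$, and then $Y_{s_1}\subset Y_s$.

The convergence statement holds for trigonometric polynomials. It extends to all $f$ by density and the maximal inequality.
\end{proof}

\section{Remarks}\label{rem}

(1) We have not decided for which $p$ the factor $(\log\log N)^8$ in Theorem \ref{th:Phi} can be removed, and we have not optimized the exponent $8$. Lemma \ref{le:sep} costs a power of the logarithm of the number of times used. In Section \ref{phi} that number is of order $\log N$. In Section \ref{sch} it is controlled by the Hilbert--Schmidt energy of a trace class martingale, an argument that is unavailable in a general algebra.

(2) The condition $s>r$ in Theorem \ref{th:Sch} cannot be dropped when $r=1$. Since $\Sc_1$ is not UMD, the individual operators $S_n$ are not uniformly bounded on $L_p(\T;\Sc_1)$.

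(3) Theorem \ref{th:Sch} also has a $\Phi$-moment form. The Marcinkiewicz theorem for Orlicz functions (see \cite[Section 3]{BC} and the references there) gives, for $1<p_\Phi\le q_\Phi<\infty$ and $1\le r<s\le\infty$,
\[
\int_\T\Phi\big(\|(S_nf)_n\|_{Y_s}\big)\le C_{\Phi,r,s}\int_\T\Phi(\|f\|_r).
\]

\end{document}
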